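\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{Gluing noncrossing triangulations:\\ a universal power law for loops}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colour the vertices of a triangulation of the sphere black or white, independently and with equal probabilities. We prove that the interface through a uniform edge has length at least $k$ with probability at most $k^{-c/\log\Delta}$, where $\Delta$ is the maximal degree and $c>0$ is universal. The triangulation is arbitrary, and the dependence on $\Delta$ is optimal. In particular, gluing any two triangulations of the $n$-gon with bounded degrees produces a random meandric system whose largest loop has at most $n^{1-c}$ points. We reach the same conclusion, by another method, for the heavy-tailed noncrossing trees that converge to uniform stable triangulations.
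\end{abstract}

\section{Introduction}

The shape of a single large random noncrossing graph is well understood. Uniform triangulations of a polygon converge to the Brownian triangulation \cite{Ald94}, and so do many other uniform models \cite{CK14}. Heavy-tailed weights lead to stable laminations \cite{Kor14}. Kortchemski \& Marzouk \cite{KM16} showed that simply generated noncrossing trees converge to the Brownian triangulation or to a uniform stable triangulation, according to the tail of their weights.

Much less is known when two such configurations are drawn on the two hemispheres of a sphere. Cycles can then cross the equator many times, and the limiting laminations do not tell how long they are. The standard example is a \emph{meandric system}, the collection of loops formed by two noncrossing perfect matchings. For two independent uniform matchings, Curien, Kozma, Sidoravicius \& Tournier \cite{CKST19} proved that the infinite system has at most one infinite path. Borga, Gwynne \& Park \cite{BGP23} conjectured that the loops behave like the interfaces of critical percolation on a random planar map, and that the largest one has $n^{(3-\sqrt2)/2+o(1)}$ points; see also \cite{Wei26}. They proved a polynomial lower bound. To our knowledge, no upper bound $n^{1-c}$ is known, either for that model or for critical percolation on a general planar triangulation. This paper settles the percolation question for all triangulations with bounded degrees.

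\paragraph{Loops on a triangulation.} By a \emph{triangulation} we mean a finite loopless planar map $T$ whose faces all have degree three. Multiple edges are allowed. Colour each vertex black or white with probability $1/2$, independently. Every face has zero or two bichromatic edges, so the duals of these edges form disjoint cycles, which we call \emph{loops}. Given a nonempty set $S$ of edges, let $|\ell|$ be the number of edges of $S$ crossed by the loop $\ell$. Write $\ell_e$ for the loop crossing $e$, with $|\ell_e|=0$ if $e$ is monochromatic.

When $S$ contains all the edges, $|\ell|$ is the length of $\ell$. In the other example of interest, $T$ is obtained by gluing two triangulations of the $n$-gon along their boundary, and $S$ is the set of the $n$ sides. The loops then draw in each hemisphere a noncrossing perfect matching of the bichromatic sides. They form a meandric system, and $|\ell|$ is the number of points of $\ell$.

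\begin{thm}\label{thm:main}
There are universal constants $c\in(0,1/2)$ and $C<\infty$ with the following property. Let $T$ be a triangulation with degrees at most $\Delta$, let $S$ be a nonempty set of edges, and let $e$ be uniform in $S$ and independent of the colours. Then, for every integer $k\ge1$,
\begin{equation}\label{eq:doubling}
\P(|\ell_e|\ge C\Delta k)\le(1-c)\,\P(|\ell_e|\ge k),
\end{equation}
and
\begin{equation}\label{eq:tail}
\P(|\ell_e|\ge k)\le k^{-c/\log\Delta}.
\end{equation}
\end{thm}

The order $1/\log\Delta$ of the exponent cannot be improved (Example~\ref{ex:sharp}). The bound \eqref{eq:tail} does not depend on the size of $T$, so it passes to every local limit of triangulations with bounded degrees, rooted at a uniform edge.

Power laws for critical planar percolation have been obtained in two ways. Russo--Seymour--Welsh theory relies on symmetries of the model, as for lattices \cite{Kes82} and Voronoi percolation \cite{Tas16}. Exact computations apply to uniform triangulations \cite{Ang03}, where they lead to stable looptrees \cite{CK15}. Neither is available on an arbitrary triangulation. The closest general result is due to Glazman, Harel \& Zelesko \cite{GHZ25}. They showed that site percolation with parameter $1/2$ on a planar graph has either no infinite cluster or infinitely many, and hence none in the invariantly amenable unimodular case. This makes loops finite in the local limits above, but gives no rate. The inequalities of Aizenman, Kesten \& Newman \cite{AKN87} and Hutchcroft \cite{Hut20} are quantitative, but they concern two large clusters of the \emph{same} colour, which is a four-arm event. A long loop is a two-arm event.

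\paragraph{Strategy.} We condition on a typical piece of loop of size $k$. If \eqref{eq:doubling} fails, the black clusters that start next to this piece reach many other such pieces, with probability close to one. We split the boundary of the piece into arcs by the square-root trick \cite{CD88}, and use the symmetry between the colours to obtain arms of alternating colours. This step follows the idea of \cite{GHZ25}. We then contradict a count of branch points in the style of Burton \& Keane \cite{BK89}.

Two features make the loss in \eqref{eq:doubling} occur over a bounded ratio of scales. First, no metric is used: an arm is long when it meets many other pieces. Second, since meeting many pieces is not a monotone event, we replace it with an increasing one, in which every \emph{possible} piece touched by the cluster is counted with its probability. Lemma~\ref{lem:explore} shows that the two counts agree.

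\paragraph{Applications.} For two glued triangulations of the $n$-gon, let $L_n$ be the largest number of sides crossed by a loop. When the triangulations are random, the colours are independent of them. We first consider models that converge to the Brownian triangulation.

\begin{cor}\label{cor:brownian}
Each of the following bounds holds with probability tending to one as $n\to\infty$.
\begin{enumerate}
\item[(i)] If both triangulations have degrees at most $\Delta$, then $L_n\le n^{1-c/\log\Delta}$, with $c>0$ universal. This covers noncrossing trees with degrees in a finite set, when their faces are triangulated in zigzag.
\item[(ii)] If both triangulations are uniform, then $L_n\le n^{1-c/\log\log n}$.
\end{enumerate}
\end{cor}

In the stable regime the degrees are polynomially large, and Theorem~\ref{thm:main} says nothing. Recall from \cite{KM16} that a simply generated noncrossing tree on the vertices of the $n$-gon is sampled with probability proportional to $\prod_u w(\deg u)$. Assume that, for some $a,b>0$, the sequence $\mu(j)=a(j+1)w(j+1)b^j$ is an aperiodic probability distribution with mean one, and that
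\begin{equation}\label{eq:heavy}
j^{\alpha}\mu([j,\infty))\ \text{ has a limit in $(0,\infty)$, for some }\alpha\in(1,2).
\end{equation}
These trees converge to the uniform $\alpha$-stable triangulation \cite[Theorem 1]{KM16}.

\begin{thm}\label{thm:stable}
Take two independent simply generated noncrossing trees satisfying \eqref{eq:heavy}. Complete each into a triangulation of the $n$-gon in any way, and glue the two. There are constants $c,C>0$, depending only on $w$, such that $\P(|\ell_e|\ge k)\le Ck^{-c}$ for all $n$, all $k\ge1$ and every side $e$. In particular, for some $c'>0$, we have $L_n\le n^{1-c'}$ with probability tending to one.
\end{thm}

Our results have two limitations. They do not cover the \emph{uniform} meandric system of \cite{CKST19,BGP23}, and Corollary~\ref{cor:brownian}(ii) misses a power law by a factor $\log\log n$ in the exponent. We return to both in Section~\ref{sec:questions}.

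\tableofcontents

\section{Segments of loops}\label{sec:segments}

In this section and the next one, we fix $T$, $S$ and an integer $k\ge1$. The estimates of this section are deterministic and hold for every colouring.

\subsection{Definitions}

A \emph{segment} is a directed walk $\gamma$ in the dual of $T$, with no repeated edge, which crosses exactly $k$ edges of $S$ and whose first and last crossed edges are in $S$. Let $V(\gamma)$ be the set of endpoints of the edges it crosses. This set is connected in $T$. The segment is \emph{present} if all the edges it crosses are bichromatic, and $X_\gamma$ is the indicator of this event. We will use the following facts.

\begin{itemize}
\item The variable $X_\gamma$ depends only on the colours in $V(\gamma)$, and does not change when all these colours are reversed.
\item If $\gamma$ is present, then its set $B(\gamma)$ of black vertices is connected, and so is its set $W(\gamma)$ of white vertices. Indeed, two consecutive crossed edges lie in a common triangle. Likewise, the black vertices along a whole loop form a connected set.
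\item A loop $\ell$ carries $2|\ell|$ present segments if $|\ell|\ge k$, and none otherwise. An edge is crossed by at most $2k$ present segments, so a vertex belongs to at most $2\Delta k$ of them.
\end{itemize}

Let $M$ be the number of present segments. Two segments are \emph{near} if their vertex sets are at graph distance at most one. In particular, a segment is near itself. Let $\deg(\gamma)$ be the number of present segments near $\gamma$.

Finally, let $\partial\gamma$ be the set of edges with exactly one endpoint in $V(\gamma)$. The other endpoint is called \emph{outer}. Contracting a fixed spanning tree of $V(\gamma)$ to a point orders $\partial\gamma$ cyclically around this point. We cut the cyclic order at a fixed place, and call the intervals of the resulting linear order \emph{arcs}.

\subsection{A typical segment has few neighbours}

\begin{lem}\label{lem:near}
We have $\sum_\gamma X_\gamma\deg(\gamma)\le700\,\Delta kM$.
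\end{lem}

\begin{proof}
Cut the sequence of edges crossed by each loop with $|\ell|\ge k$ into consecutive \emph{blocks}, each containing between $k$ and $2k-1$ edges of $S$. The number $b$ of blocks is at most $M/(2k)$. Define the vertices of a block, and nearness of blocks, as for segments. We claim that the number $q$ of unordered pairs of distinct near blocks is at most $18\Delta b$.

We use the sampling method of Clarkson \& Shor \cite{CS89}. For each near pair, choose as a witness a common vertex if there is one, and otherwise two adjacent vertices, one in each block. Keep each block independently with probability $p=1/(2\Delta)$. A pair \emph{survives} if its two blocks are kept and no other block containing a witness vertex is kept. A vertex belongs to at most $\Delta$ blocks, so this has probability at least $p^2(1-p)^{2\Delta-2}\ge p^2/3$.

The surviving pairs form a planar graph on the kept blocks. To see this, draw each kept block as the piece of its loop between the midpoints of its first and last edges. These curves are disjoint. If a vertex belongs to exactly one or two kept blocks, join it to each of them by half an edge of that block. If the two endpoints of an edge belong to exactly one kept block each, and these blocks differ, draw this edge as well. No kept block crosses it. Now contract each block together with the vertices that belong to no other kept block. Every surviving pair is then joined by a curve, and these curves do not cross. Euler's formula gives $qp^2/3\le3pb$, which is the claim.

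A block shares an edge with at most $6k$ present segments. Two near present segments share edges with two blocks that are near or equal. The sum in the statement is therefore at most $(6k)^2(b+2q)\le36k^2\cdot37\Delta\cdot M/(2k)\le700\,\Delta kM$.
\end{proof}

\subsection{Few segments are branch points}

Let $U$ be a set of vertices. A present segment $\gamma$ is \emph{$U$-branching} if there are edges $e_1<\dots<e_{16}$ in $\partial\gamma$ whose outer endpoints have alternating colours, and each of these endpoints is joined to $U$ by a monochromatic path avoiding $V(\gamma)$.

\begin{lem}\label{lem:branch}
A family of $U$-branching segments with pairwise disjoint vertex sets has at most $3|U|$ members.
\end{lem}

\begin{proof}
Let $\gamma$ be in the family. Partition $\{1,\dots,16\}$ according to the monochromatic cluster of $T\setminus V(\gamma)$ that contains the outer endpoint of $e_i$. This partition is noncrossing. Otherwise, after contracting $V(\gamma)$, two closed curves on the sphere would cross exactly once. Also, consecutive integers lie in different classes.

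Let $r$ be the number of classes. If $i<j$ are successive elements of a class, then $i+1$ is the smallest element of another class. There are $16-r$ such pairs, so $16-r\le r-1$ and $r\ge9$. Hence at least five distinct clusters of $T\setminus V(\gamma)$ have the same colour, meet $U$ and are adjacent to $V(\gamma)$. Suppose that they are black. Then one of the following holds.
\begin{enumerate}
\item[(a)] Three of them are adjacent to $B(\gamma)$.
\item[(b)] Three of them are not adjacent to $B(\gamma)$. These are then black clusters of $T$ itself, and they are adjacent to $W(\gamma)$.
\end{enumerate}
Let $u$ be the number of black vertices in $U$. We show that at most $u$ segments of the family satisfy (a), and at most $2u$ satisfy (b). The same bounds for white then complete the proof.

For (a), contract each of the disjoint connected sets $B(\gamma)$ in the black subgraph. In each black cluster meeting $U$, take a minimal tree containing the images of all its vertices in $U$. These trees have at most $u$ leaves in total, and hence at most $u$ vertices of degree three or more. If $\gamma$ satisfies (a), then the image of $B(\gamma)$ separates three vertices of $U$ from one another within their cluster. So it is one of these vertices.

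For (b), contract the sets $W(\gamma)$ of the $m$ segments concerned, as well as the black clusters meeting $U$. Adjacency between the two kinds of sets defines a simple bipartite planar graph with at most $m+u$ vertices and at least $3m$ edges. Thus $3m\le2(m+u)$.
\end{proof}

\section{A power law on every triangulation}\label{sec:main}

We now let the colours be random. Put $p_\gamma=\E[X_\gamma]$, and discard the segments with $p_\gamma=0$. Set
\begin{equation}\label{eq:constants}
\varepsilon=200^{-17},\qquad D=700\,\Delta k/\varepsilon,\qquad\lambda=6400\,D,\qquad K=18\lambda/(\varepsilon k).
\end{equation}
Note that $K$ is a universal integer multiple of $\Delta$. A segment $\gamma$ is \emph{good} if $\E[\deg(\gamma)\mid X_\gamma=1]\le D$. This is a deterministic property of $\gamma$.

\subsection{An increasing substitute for the number of segments}

Fix a segment $\gamma$, and let $\mathcal R$ be the set of good segments that are not near $\gamma$. In this subsection and the next one, everything depends only on the colours in $H=T\setminus V(\gamma)$. Conditioning on $X_\gamma=1$ therefore has no effect.

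For $I\subset\partial\gamma$, let $\mathcal C(I)$ be the union of the black clusters of $H$ that contain the outer endpoint of an edge of $I$. Define
\begin{align*}
N(I)&=\#\{\rho\in\mathcal R:\ \rho\text{ is present and }B(\rho)\subset\mathcal C(I)\},\\
A(I)&=\sum_{\rho\in\mathcal R}p_\rho\,\one\{V(\rho)\text{ meets or is adjacent to }\mathcal C(I)\}.
\end{align*}
Unlike $N(I)$, the variable $A(I)$ is an increasing function of the set of black vertices. It is also subadditive in $I$.

\begin{lem}\label{lem:explore}
For every $I\subset\partial\gamma$, every $t\ge D$ and every $L>0$,
\[
\P\big(A(I)<t,\ N(I)\ge L\big)\le\frac{t+D}{L}
\qquad\text{and}\qquad
\P\big(A(I)\ge t,\ N(I)<t/4\big)\le\frac{64D}{t}.
\]
\end{lem}

\begin{proof}
We explore $\mathcal C(I)$ one vertex at a time, following a fixed rule. First query the colours of the outer endpoints of $I$. Then repeatedly query a new vertex of $H$ adjacent to a black vertex already queried. A segment $\rho\in\mathcal R$ is \emph{touched} when a vertex of $V(\rho)$ is queried for the first time. Call this vertex $x_\rho$. No segment of $\mathcal R$ contains an outer endpoint. So, when the exploration is complete, the sum of $p_\rho$ over the touched segments is $A(I)$.

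Stop the exploration as soon as this sum reaches $t$, if it ever does. Let $\tau_\rho$ be the indicator that the stopped exploration touches $\rho$, and put $\widetilde A=\sum_\rho\tau_\rho p_\rho$. A vertex belongs to at most $2\Delta k\le D$ present segments, so one query adds at most $D$ to the sum. Hence $\widetilde A\le t+D$.

Both $\tau_\rho$ and $x_\rho$ are determined by the colours outside $V(\rho)$, since no other colour is read before $\rho$ is touched. It follows that
\[
\E\Big[\sum_\rho\tau_\rho X_\rho\Big]=\E[\widetilde A]\le t+D.
\]
If $A(I)<t$, then the stopped exploration is complete and $N(I)\le\sum_\rho\tau_\rho X_\rho$. Markov's inequality gives the first bound.

For the second bound, put
\[
Y_\rho=\tau_\rho X_\rho\,\one\{x_\rho\text{ is black}\}\qquad\text{and}\qquad Z_\rho=Y_\rho-\tau_\rho p_\rho/2.
\]
If $Y_\rho=1$, then $x_\rho\in\mathcal C(I)$, and so the connected set $B(\rho)$ lies in $\mathcal C(I)$. Thus $N(I)\ge\sum_\rho Y_\rho$. Reversing the colours in $V(\rho)$ preserves $X_\rho$, whence
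\begin{equation}\label{eq:centred}
\E[Z_\rho\mid\text{the colours outside }V(\rho)]=0.
\end{equation}

Order the touched segments by the time at which they are touched, breaking ties in a fixed way. For $\rho\ne\rho'$, let $O$ be the event that both are touched and $\rho$ comes first. The event $O$, and the vertex $x_\rho$ on $O$, are determined by the colours outside $V(\rho')$. By \eqref{eq:centred} applied to $\rho'$,
\[
\E[\one_OZ_\rho Z_{\rho'}]=\E[\one_OY_\rho Z_{\rho'}].
\]
If $V(\rho)\cap V(\rho')=\varnothing$, then $\one_OY_\rho$ is also determined by the colours outside $V(\rho')$, and the right side vanishes. Otherwise we bound it by $\E[\one_{O'}X_\rho X_{\rho'}]$. Here $O'\supset O$ is the event that the stopped exploration queries a vertex of $V(\rho)\cup V(\rho')$, and that the first such vertex is in $V(\rho)$. This event is determined by the colours outside $V(\rho)\cup V(\rho')$, and it implies $\tau_\rho=1$. So
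\[
\E[\one_OZ_\rho Z_{\rho'}]\le\E[\tau_\rho]\,\E[X_\rho X_{\rho'}].
\]
We also have $\E[Z_\rho^2]\le\E[\tau_\rho]\,p_\rho$. Since the segments of $\mathcal R$ are good,
\[
\E\Big[\Big(\sum_\rho Z_\rho\Big)^2\Big]\le2\sum_\rho\E[\tau_\rho]\,\E[X_\rho\deg(\rho)]\le2D\,\E[\widetilde A]\le4Dt.
\]
If $A(I)\ge t$ and $N(I)<t/4$, then $\widetilde A\ge t$ and $\sum_\rho Z_\rho\le-t/4$. Chebyshev's inequality gives the second bound.
\end{proof}

\subsection{Alternating arms}

Define $N^\circ(I)$ in the same way as $N(I)$, with the two colours exchanged. Say that $\gamma$ is \emph{rich} if there are disjoint arcs $I_1<\dots<I_{16}$ of $\partial\gamma$ such that $N(I_i)\ge\lambda/4$ for odd $i$ and $N^\circ(I_i)\ge\lambda/4$ for even $i$.

We use Harris' inequality \cite{Har60}: under a product measure, decreasing events are positively correlated.

\begin{lem}\label{lem:rich}
If $\P(A(\partial\gamma)<16\lambda)<200^{-16}$, then $\gamma$ is rich with probability at least $1/2$.
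\end{lem}

\begin{proof}
Put $f(I)=\P(A(I)<\lambda)$, so that $f(\varnothing)=1$. Adding to $I$ an edge whose outer endpoint is white does not change $A(I)$. By Harris' inequality, adding one edge to $I$ thus divides $f(I)$ by at most two.

Cut $\partial\gamma$ from left to right into arcs, ending each arc as soon as its value of $f$ is at most $1/100$. Every arc, including a possibly unfinished last one, satisfies $f>1/200$. If fewer than $16$ arcs were finished, then at most $16$ arcs would cover $\partial\gamma$. Subadditivity and Harris' inequality would give $\P(A(\partial\gamma)<16\lambda)\ge200^{-16}$, contrary to the assumption.

We thus obtain deterministic arcs $I_1<\dots<I_{16}$ with $f(I_i)\le1/100$. By Lemma~\ref{lem:explore},
\[
\P(N(I_i)<\lambda/4)\le\frac1{100}+\frac{64D}{\lambda}=\frac1{50}.
\]
The variables $N(I_i)$ and $N^\circ(I_i)$ have the same law, and a union bound completes the proof.
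\end{proof}

On the other hand, planarity leaves room for only a few rich segments.

\begin{lem}\label{lem:fewrich}
For every colouring, at most $3M/100$ present segments are rich and satisfy $\deg\le D$.
\end{lem}

\begin{proof}
Let $m$ be their number. Choosing greedily, we find a family of at least $m/D$ of them with pairwise disjoint vertex sets. Select every present segment independently with probability $16/\lambda$. Let $U$ consist of the two endpoints of the first edge crossed by each selected segment, so that the mean of $|U|$ is at most $32M/\lambda$.

A set of at least $\lambda/4$ present segments contains no selected one with probability at most $e^{-4}$. Hence a rich segment is $U$-branching with probability at least $1-16e^{-4}\ge1/2$. Lemma~\ref{lem:branch} gives $m/(2D)\le96M/\lambda$, that is, $m\le3M/100$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose, for a contradiction, that
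\begin{equation}\label{eq:noloss}
\P(|\ell_e|\ge Kk)>(1-\varepsilon)\,\P(|\ell_e|\ge k).
\end{equation}
Then $\E[M]=2|S|\,\P(|\ell_e|\ge k)>0$. Choose a segment $\gamma$ with probability $p_\gamma/\E[M]$, and then a colouring conditioned on $X_\gamma=1$. Denote the joint law by $\mathbf P$. The $\mathbf P$-probability of a property is the expected number of present segments having it, divided by $\E[M]$. Lemma~\ref{lem:near} shows that the mean of $\deg(\gamma)$ under $\mathbf P$ is at most $\varepsilon D$. Therefore
\begin{equation}\label{eq:typical}
\mathbf P(\deg(\gamma)>D)\le\varepsilon\qquad\text{and}\qquad\mathbf P(\gamma\text{ is not good})\le\varepsilon.
\end{equation}

Let $\ell$ be the loop carrying $\gamma$. By \eqref{eq:noloss}, $\mathbf P(|\ell|<Kk)\le\varepsilon$. By \eqref{eq:typical}, the probability that fewer than half of the segments on $\ell$ are good is at most $2\varepsilon$. So, with probability at least $1-4\varepsilon$, the loop $\ell$ carries at least $Kk-D$ good segments that are not near $\gamma$.

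Each such segment $\rho$ is counted in $N(\partial\gamma)$. Indeed, a black path along $\ell$ joins $B(\rho)$ to $B(\gamma)$, and its last vertex before it first enters $V(\gamma)$ is an outer endpoint. The first bound of Lemma~\ref{lem:explore} and \eqref{eq:constants} now give
\[
\mathbf P\big(A(\partial\gamma)<16\lambda\big)\le4\varepsilon+\frac{16\lambda+D}{Kk-D}\le5\varepsilon.
\]
With probability at least $1/2$, the segment $\gamma$ is thus such that $\P(A(\partial\gamma)<16\lambda)\le10\varepsilon<200^{-16}$. By Lemma~\ref{lem:rich}, $\mathbf P(\gamma\text{ is rich})\ge1/4$. But Lemma~\ref{lem:fewrich} and \eqref{eq:typical} bound this probability by $3/100+\varepsilon$. This contradiction proves \eqref{eq:doubling}.

The integer $K$ does not depend on $k$, and $\P(|\ell_e|\ge1)=1/2$. If $K^j\le k<K^{j+1}$, iterating gives
\[
\P(|\ell_e|\ge k)\le(1-\varepsilon)^{j+1}\le k^{-\varepsilon/\log K}.
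\]
Since $\Delta\ge2$, the ratio $\log K/\log\Delta$ is bounded by a universal constant, and \eqref{eq:tail} follows. \qed

\begin{ex}\label{ex:sharp}
Fix $d\ge5$. Let $F$ consist of a path $x_1,\dots,x_{2d+2}$ and two adjacent vertices $u,v$, each joined to all the $x_i$. This triangulation is the gluing of two fans. If $u$ and $v$ have different colours, then both colour classes are connected, so a single loop crosses all the bichromatic edges. Some assumption on the degrees is therefore needed in Theorem~\ref{thm:main}.

Call $x_1x_2$ the entrance of $F$, and call the $d$ edges $x_3x_4,\,x_5x_6,\dots$ its exits. Attach a new copy of $F$ to each exit, by slitting this exit and the entrance of the copy and gluing the two slits. Continue until there are $h$ generations of copies. The result has degrees at most $\Delta=2d+3$. Let $S$ be the set of the $d^h$ exits of the last generation, and let $\ell$ be the loop through the first entrance.

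An edge of $S$ is crossed by $\ell$ as soon as it is bichromatic, together with the $h$ entrances and the $h$ edges $uv$ of the copies leading to it. These $2h+1$ edges are disjoint, so $\E|\ell|\ge(d/4)^h/2$. For $k=\lceil(d/4)^h/4\rceil$ we obtain
\[
\P(|\ell_e|\ge k)\ge d^{-h}\,\E\big[|\ell|\one_{|\ell|\ge k}\big]\ge4^{-h-1}.
\]
Letting $h\to\infty$, the exponent in \eqref{eq:tail} cannot exceed $\log4/\log(d/4)$, which is of order $1/\log\Delta$.
\end{ex}

\section{Applications to random noncrossing configurations}

From now on, $S$ is the set of sides of the $n$-gon. A loop with $|\ell|\ge k$ accounts for at least $k$ sides, so for $e$ uniform in $S$,
\begin{equation}\label{eq:largest}
\P(L_n\ge k)\le\frac nk\,\P(|\ell_e|\ge k).
\end{equation}

\subsection{The Brownian case}

\begin{proof}[Proof of Corollary~\ref{cor:brownian}]
If both triangulations have degrees at most $\Delta$, then their gluing has degrees at most $2\Delta$. Let $\delta=c/\log(2\Delta)\le1$, with $c$ as in Theorem~\ref{thm:main}. By \eqref{eq:tail} and \eqref{eq:largest},
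\[
\P(L_n\ge n^{1-\delta/3})\le n^{1-(1+\delta)(1-\delta/3)}\le n^{-\delta/3}.
\]
This proves (i), once we note that a zigzag triangulation adds at most two diagonals at each corner of a face. For (ii), the maximal degree of a uniform triangulation of the $n$-gon is $O(\log n)$ with probability tending to one \cite{DFHNS99}. We apply the same bound conditionally on the two triangulations.
\end{proof}

\subsection{The stable case}

Here the large degrees help. A vertex of high degree in the upper tree and one in the lower tree often have common neighbours on both sides of a given point. They then form a closed walk of length four around this point. We show that this happens with positive probability at every scale. Constants may now depend on $w$. We put $\beta=1/\alpha\in(1/2,1)$ and label the vertices of the polygon by $\Z/n\Z$.

\paragraph{The structure of one tree.} We recall some facts from \cite[Sections 2.2, 5.1 and 5.2]{KM16}. Rooted at $0$, the tree is a Bienaym\'e--Galton--Watson tree conditioned to have $n$ vertices. Its root has an offspring law $\mu_\varnothing$ with $j\mu_\varnothing(j)$ proportional to $\mu(j-1)$, and its other vertices have offspring law $\mu$. Each non-root vertex with $d$ children carries an independent uniform label $l\in\{0,\dots,d\}$. Its subtree fills an arc of the polygon. The subtrees of its children appear in order along this arc, and the vertex itself sits after the first $l$ of them.

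Let $Y,Y_1,Y_2,\dots$ be the sizes of independent unconditioned trees with offspring law $\mu$. Kemperman's formula and the local limit theorem give
\begin{equation}\label{eq:sizes}
\P(Y=j)\sim c_1j^{-1-\beta}\qquad\text{and}\qquad\P(Y_1+\dots+Y_d=j)\le Cd\,j^{-1-\beta}.
\end{equation}
The probability that the tree with modified root has size $n$ is also of order $n^{-1-\beta}$. Since $\beta>1/2$, the strong renewal theorem of Garsia \& Lamperti \cite{GL62} gives
\begin{equation}\label{eq:renewal}
u(j):=\sum_{d\ge0}\P(Y_1+\dots+Y_d=j)\sim c_2j^{\beta-1}.
\end{equation}

The vertices whose subtrees have more than $n/2$ elements form a path $v_0,\dots,v_h$ starting from the root. For $i<h$, the $i$-th \emph{slice} consists of $v_i$ with its label, the rank of $v_{i+1}$ among its children, and the labelled subtrees of its other children. Successive slices fill a growing interval of positions around $0$.

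Let $\Q$ be the law of an infinite sequence of independent slices, defined as follows. The number $d$ of children has law $\mu(d-1)$ for slice $0$, and law $d\mu(d)$ for the other slices. The rank and the label are uniform, and the other subtrees are independent and unconditioned. Under $\Q$, positions belong to $\Z$. Under $\P$, the probability that the first slices take prescribed values, of total size $s<n/2$, is their $\Q$-probability times a factor of order $n^{1+\beta}\P(Y=n-s)$. Hence
\begin{equation}\label{eq:domination}
\P(\text{these slices})\le C\,\Q(\text{these slices}).
\end{equation}
We have $\P(Y_1+\dots+Y_d\ge x)\le d\,\E[Y\wedge x]/x\le Cdx^{-\beta}$. Together with \eqref{eq:heavy}, this shows that the size $|\xi|$ of any slice satisfies
\begin{equation}\label{eq:slice}
\Q(|\xi|>x)\le Cx^{\beta-1}\qquad(x\ge1).
\end{equation}

\paragraph{Barriers.} Consider now two trees and the colouring. A \emph{barrier} consists of two black positions $-b<0<a$ which have a common black neighbour in each of the two trees.

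\begin{lem}\label{lem:barrier}
Take two independent sequences with law $\Q$, and colour $\Z$ independently. With probability at least $1-Cr^{-c}$, there is a barrier formed within initial slices of total size at most $r$.
\end{lem}

\begin{proof}
We proceed in rounds. At the start of a round, we have a number $s$ that exceeds the total size of the slices revealed in both sequences, and we have revealed the colours in $[-s,s]$. Initially, $s$ is a large constant plus the sizes of the two root slices. During the round, we reveal $t=\lceil s^{1-\beta}\rceil$ new slices in each sequence. We add their sizes to $s$ to obtain $s'$, and reveal the colours in $[-s',s']$. We claim that each round creates a barrier with conditional probability at least some $c_3>0$.

Fix large constants $B$ and then $A$, and let $m=\lceil As^\beta\rceil$. A slice is \emph{wide} if it has $d\ge3m$ children, and its rank and its label both lie in $(d/3,2d/3)$. By \eqref{eq:heavy}, this has probability of order $A^{1-\alpha}/t$. By \eqref{eq:slice} and a truncated first moment, $t$ slices have total size greater than $(B-1)s$ with probability at most $CB^{\beta-1}$. Summing over the index of the first wide slice, we see that the following event has probability bounded below, in each sequence: one of the new slices is wide, and the new slices preceding the first wide one have total size at most $(B-1)s$.

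Condition on this event in both sequences. The first $m$ subtrees of each of the two wide slices are independent and unconditioned. They fill consecutive positive positions. Their right ends are thus the first $m$ steps of two independent renewal processes with step $Y$, started in $[0,Bs]$. Extend these processes forever, and let $Z$ be the number of their common points in $[2Bs,3Bs]$. By \eqref{eq:renewal} and $2\beta>1$,
\[
\E[Z]\ge c(Bs)^{2\beta-1},\qquad\E[Z^2]\le2\,\E[Z]\sum_{0\le j\le Bs}u(j)^2\le C\,\E[Z]\,(Bs)^{2\beta-1}.
\]
So $\P(Z>0)\ge c_4$, where $c_4>0$ does not depend on $A$. After the first common point in this interval, both next steps equal $1$ with probability $\mu(0)^2$. The probability that one of the processes is still at most $3Bs$ after $m-1$ steps is at most $2\,\P(Y\le3Bs)^{m-1}$. This is less than $c_4\mu(0)^2/2$ when $A$ is large.

Hence, with probability bounded below, the main vertices of the two wide slices have a common leaf child at a position $a>s$. The last $m$ subtrees give, independently, a common leaf child at a position $-b<-s$. By the condition on the labels, the two main vertices then lie outside $[-s,s]$ too. These vertices, of which there are at most four, are all black with conditional probability at least $1/16$. This proves the claim.

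Finally, \eqref{eq:slice} shows that $s'>xs$ with conditional probability at most $Cx^{\beta-1}$. With $\kappa=(1-\beta)/2$, the value $s_J$ reached after $J$ rounds thus satisfies $\E[s_J^\kappa]\le C^{J+1}$. The probability of failure is at most $(1-c_3)^J+C^{J+1}r^{-\kappa}$, and we take for $J$ a small multiple of $\log r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The laws of the trees are invariant under rotation, and we will only use edges of the trees. So we may assume that $e$ joins $0$ and $1$. A barrier gives a closed walk of black vertices, which goes from $a$ to $-b$ in one hemisphere and comes back in the other. No loop meets it. After a small perturbation, it crosses the equator only at $a$ and $-b$. The loop $\ell_e$ can therefore only cross sides between $-b$ and $a$. It remains to transfer Lemma~\ref{lem:barrier} to finite trees.

Let $r\le n/4$. We first bound the probability that all the slices of a tree together have size at most $r$. On this event, for some $i\le r$, the subtree of $v_i$ has size $n'\ge n-r$, while the subtrees of its children all have size at most $n/2$. Given the previous slices, the subtree of $v_i$ is a Bienaym\'e--Galton--Watson tree conditioned to have size $n'$, with modified root if $i=0$. By \eqref{eq:sizes} and \eqref{eq:heavy}, its root has more than $n^{1/20}$ children with probability at most $Cn^{-(\alpha-1)/20}$. If it has $d\le n^{1/20}$ children, then for large $n$ two of their subtrees must have size at least $n/(5d)$. By \eqref{eq:sizes}, this has conditional probability at most
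\[
Cn^{1+\beta}\max_{d\le n^{1/20}}d^2\,(n/d)^{-\beta}\,(n/d)^{-1-\beta}\le Cn^{-1/4}.
\]
The event in question thus has probability at most $Crn^{-c}$.

Outside this event, reveal the slices of each tree until their total size first exceeds $r$. This size is still less than $n/2$, by the definition of the slices. So \eqref{eq:domination} applies, and Lemma~\ref{lem:barrier} gives
\[
\P(|\ell_e|>2r)\le Cr^{-c}+Crn^{-c}.
\]
For $k\le n$, we take for $r$ a small enough power of $k$. For $k>n$ there is nothing to prove. The bound on $L_n$ follows from \eqref{eq:largest}.
\end{proof}

\section{Further questions}\label{sec:questions}

In Lemma~\ref{lem:rich}, the same arcs serve for both colours. This requires a single measure that is both positively associated and invariant under reversal of the colours. We do not know how to represent two independent uniform matchings by such measures.

\begin{ques}
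Does the largest loop of a uniform meandric system of size $n$ have at most $n^{1-c}$ points?
\end{ques}

The degrees enter the proof of Theorem~\ref{thm:main} only through the number of present segments near a given segment or vertex. For two uniform triangulations, we expect a vertex of high degree to be visited by few long strands.

\begin{ques}
Can the factor $\log\log n$ be removed from Corollary~\ref{cor:brownian}(ii)?
\end{ques}

Finally, a loop can be cut into pieces that overlap little and that are certified by their own colours. We have no such decomposition for clusters.

\begin{ques}
Does the analogue of \eqref{eq:tail} hold for the volume of the cluster of a uniform vertex?
\end{ques}

\end{document}
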